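\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}

\title{Dynamic Approximate Distances: Near-Optimal Worst-Case APSP\\ and Faster Batch Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van den Brand and Nanongkai [FOCS'19] studied dynamic graphs in which a query names two node sets $I,J$ and asks for $(1+\eps)$-approximate distances on all of $I\times J$. Their main theorem has one part for directed weighted graphs and one for undirected unweighted graphs. We improve the all-pairs end of the first part and the entire trade-off of the second. Both of our algorithms are deterministic and have worst-case bounds.

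\emph{Near-optimal APSP for directed graphs:} We maintain all approximate distances of a digraph with real weights in $[1,W]$ in $\tO(n^2\eps^{-2}\log W)$ time per update. An update may change all edges at a node, paths can be reported, and fast matrix multiplication is not used. This settles three questions of van den Brand and Nanongkai for approximate APSP.

\emph{Faster batch queries for undirected graphs:} For constant $\eps$ we lower the update time by a polynomial factor at every point of their trade-off, and we allow real weights. For example, single-source distances take $O(n^{1.501})$ time per update, and $O(n^{1.529})$ update time suffices for pair queries in $O(n^{0.473})$ time. The earlier bounds for these two tasks stay at $n^{1.75}$ or above even if $\omega=2$.
\end{abstract}

\section{Introduction}

A dynamic shortest paths algorithm keeps distance information available while its input graph changes. The all-pairs (APSP), single-source (SSSP) and single-pair versions are all covered by the following problem from \cite{BN19}.

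\begin{problem}[Batch-query distances]\label{prob}
Preprocess an $n$-node graph $G$ with real edge weights in $[1,W]$. An \emph{edge update} inserts, deletes or reweights one edge. A \emph{query} consists of node sets $I,J$ of sizes $n^{\delta_1},n^{\delta_2}$. It is answered by a value in $[\dist(u,v),(1+\eps)\dist(u,v)]$ for every $(u,v)\in I\times J$.
\end{problem}

A \emph{node update}, which replaces all edges incident to one node, is more general than an edge update. We write $\omega(a,b,c)$ for the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix.

The main theorem of \cite{BN19} is a Monte Carlo algorithm for Problem~\ref{prob} with a trade-off parameter $s$. Its query time is $n^{\omega(\delta_1,1-s,\delta_2)}$ on directed weighted graphs. On undirected unweighted graphs it is $n^{\omega(\delta_1,s+\nu,\delta_2)}$, for a second parameter $\nu$. In both cases an update costs at least $n^{1.5+s}$ for paths with up to $n^s$ edges, and at least $n^{2-s}$ for longer paths. Hence no progress on matrix multiplication can bring these bounds below $n^{1.75}$. We prove the following two theorems.

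\begin{theorem}[Directed graphs]\label{thm:dir}
For $0<\eps\le1$ there is a deterministic algorithm that explicitly maintains $(1+\eps)$-approximate all-pairs distances of a directed graph with real weights in $[1,W]$ under node updates, with the following worst-case times.
\begin{itemize}
\item Preprocessing: $\tO(n^3\eps^{-2}\log W)$.
\item Update: $\tO(n^2\eps^{-2}\log W)$.
\item Query: $O(|I||J|)$.
\end{itemize}
For any pair with a finite estimate, it reports a walk no longer than the estimate in constant time per edge. It does not use fast matrix multiplication.
\end{theorem}

\begin{theorem}[Undirected graphs]\label{thm:undir}
Fix constants $\eps,\zeta,\mu\in(0,1]$. There are deterministic algorithms for Problem~\ref{prob} on undirected graphs with real weights in $[1,W]$ whose worst-case times, up to a factor $O(n^\zeta\log W)$, are $n^\omega$ for preprocessing and either
\begin{itemize}
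\item[(a)] $n^{\omega(1,1,\mu)-\mu}+n^{\omega(1,\mu,\mu)}$ per update and $n^{\omega(\delta_1,\mu,\delta_2)}$ per query, or
\item[(b)] $n^{\omega(1,1,\mu)-\mu}+n^{\mu\omega}$ per update and $n^{\omega(\delta_1,\mu,\delta_2)}+n^{\omega(\delta_1,\mu,\mu)}$ per query.
\end{itemize}
\end{theorem}

Some aspects of \cite{BN19} are not improved. We give no new subquadratic update bound for directed graphs. The preprocessing in Theorem~\ref{thm:dir} is cubic, where theirs is subcubic, and Theorem~\ref{thm:undir} treats $\eps$ as a constant.

\subsection{Consequences}

Numerical exponents for our algorithms use the recent bound $\omega\le9/4$ \cite{Ope26} and its rectangular extension \cite{Uzn26}. These bounds also speed up earlier algorithms, and the comparisons below take this into account. Our theorems answer two questions.

\begin{question}[from \cite{BN19}]\label{q1}
Is there an algorithm for approximate APSP with $\tO(n^2)$ worst-case update time? Can it avoid fast matrix multiplication? Can it report paths?
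\end{question}

\begin{question}\label{q2}
On undirected graphs, is an update time below $n^{1.75}$ possible for weighted SSSP, or together with sublinear query time?
\end{question}

\paragraph{APSP}
Demetrescu and Italiano \cite{DI04} maintain exact distances in $\tO(n^2)$ \emph{amortized} time per node update. After work in \cite{ACK17,PW20}, the best worst-case bound for exact distances is Mao's randomized $\tO(n^{2.5})$ \cite{Mao24}.

For approximate distances in weighted digraphs, \cite{BN19} obtained $n^{2.045}$ per edge update. This has now become $n^{2+o(1)}$, because $\omega(1,\frac12,1)=2$ \cite{Uzn26}. That algorithm is randomized and reports no paths. Under node updates its approach pays $n^2h$ for paths with at most $h$ edges and an $n\times(n/h)\times n$ product for the others, which is still polynomially more than $n^2$. Van den Brand and Karczmarz \cite{BK23} gave a deterministic path-reporting algorithm with update time below $n^\omega$, again using fast matrix multiplication. For unweighted digraphs, \cite{KS23} has $\tO(n^2)$ node updates, but takes $\tO(n)$ time per queried pair.

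Theorem~\ref{thm:dir} answers all three parts of Question~\ref{q1} positively. To our knowledge, no worst-case bound of $n^{2+o(1)}$ for weighted digraphs was known with any one of the following features: node updates, determinism, path reporting, or no fast matrix multiplication. The bound is optimal up to logarithmic factors for an explicit matrix and constant $\eps$, since one update can disconnect $\Omega(n^2)$ pairs. It carries over to transitive closure and to $(1+\eps)$-approximate diameter, radius and eccentricities.

\paragraph{Distance oracles}
Put $\kappa=s+\nu$ in the undirected trade-off of \cite{BN19}. Their update time has a further term of size at least $n^{2-\nu}$, so it is at least $n^{\max\{2-\kappa/2,\,1.75\}}$. Theorem~\ref{thm:undir}(a) with $\mu=\min\{\kappa,0.472\}$ matches their query time up to the factor $n^\zeta$, and has update time $n^{\max\{2-\kappa,\,1.528\}+\zeta}$. This is a polynomial improvement for every $\kappa>0$.

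Van den Brand, Forster and Nazari \cite{BFN22} had improved the unweighted oracle to $n^{1.788}$ update and $n^{0.45}$ query time. They keep the division into short and long paths, and with it the $n^{1.75}$ limit. At this query time our update time is $n^{1.55+\zeta}$.

\paragraph{SSSP and single pairs}
For weighted graphs, the SSSP bound of \cite{BN19} was $n^{1.823}$, and it is subject to the same limit. Theorem~\ref{thm:undir}(b) with $\mu=1/2$ gives $n^{1.5+\zeta}$ on undirected graphs, even for $n^{1/3}$ sources chosen at query time. Such an SSSP bound was known only without weights \cite{BHG21,BFN22}. Together with the previous paragraph, this answers Question~\ref{q2}.

For a single pair in a weighted undirected graph, $\mu=0.623$ gives update and query time $n^{1.402}$. The previous bound was $n^{1.72}$ \cite{AB24}, and it is at least $n^{5/3}$ for any value of $\omega$; that algorithm also reports a path. The recent exact algorithm of \cite{BKP26} concerns unweighted digraphs and has superlinear query time.

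\paragraph{Techniques}
Theorem~\ref{thm:dir} builds on the congestion method of \cite{ACK17,PW20,Mao24}. It uses Thorup's idea, from planar digraphs, of describing all routes through a directed path by a few connections per node \cite{Tho04}. It also uses exponential prices as in online routing \cite{AAP93}. The new steps are to cover the congested nodes of a general digraph by few paths, and to repair stored routes with only an additive increase in congestion.

Theorem~\ref{thm:undir} combines a sparse auxiliary graph with algebraic short distances, as \cite{BHG21,BFN22} do for unweighted graphs. The new ingredient is a hopset of Thorup--Zwick type \cite{TZ06,HP19,EN19} in which each update changes few edges. Promoting the endpoints of updated edges to terminals is an idea from dynamic vertex sparsifiers \cite{KMP24}.

\section{Technical Overview}

\subsection{Directed Graphs}

\paragraph{Congestion}
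Suppose we store shortest paths to and from $r$ centers, and forbid a node once about $n$ stored paths use it. An update then destroys about $n$ paths, and we can afford $n$ time for each. The forbidden nodes must become centers of a further structure. If paths have $h$ nodes, there may be $rh$ forbidden nodes. This factor $h$ is what makes earlier combinatorial algorithms superquadratic.

\paragraph{Paths as centers}
Each forbidden node lies on about a $1/r$ fraction of the stored paths, so $\tO(r)$ of these \emph{paths} cover all forbidden nodes. When distances are approximate, a path is almost as cheap a center as a single node. We call such a path a hub. Raising the congestion threshold by a polylogarithmic factor makes the number of hubs halve from one structure to the next.

\paragraph{Repair}
A destroyed route is rebuilt by extending a surviving one. This adds congestion along the surviving route, which may contain forbidden nodes. We control it by giving nodes exponential prices and rebuilding the expensive routes too. With a suitable price threshold, the drop in total price pays for the extra work. A batch of $\Delta$ updates then costs $\tO(\Delta n^2)$ and raises congestion only additively. We can therefore stack $\log n$ batches of halving sizes, which yields a worst-case bound.

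\subsection{Undirected Graphs}

We add shortcut edges and keep a set of about $n^\mu$ terminals. Every distance is approximated by a walk with only polylogarithmically many edges between consecutive terminals. The algebraic part thus needs polynomials of polylogarithmic degree, where \cite{BN19} needs degree $n^s$. Shortcuts are dyadic pieces of shortest-path trees with small overlap. An update therefore changes few of them, and the matrix of walk counts changes by a term of low rank.

\section{Preliminaries}

\paragraph{Model and notation}
We use a real RAM with arithmetic operations and comparisons. We assume $W\ge2$ and that $n$ exceeds a suitable constant. The notation $\tO$ hides factors polylogarithmic in $n/\eps$. The length of a walk $P$ is $w(P)$. The graph $G-F$ is $G$ without the nodes of $F$; distances in it to or from $F$ are infinite.

\paragraph{Matrix multiplication}
The first lemma below is used only to evaluate exponents. The second is used only in Section~\ref{sec:undir}.

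\begin{lemma}[{\cite[Theorem 1.1]{Uzn26}}]
Let $a\ge b\ge c>0$. In characteristic zero, $\omega(a,b,c)=a+b$ if $c\le\frac{ab}{a+b}$. Otherwise $\omega(a,b,c)\le\frac{a+b+c}2+\frac14\left(\frac{ab}c+\frac{ac}b+\frac{bc}a\right)$.
\end{lemma}

\begin{lemma}[\cite{Zwi02}]\label{lem:zwick}
Let $\eps$ be constant and let all entries lie in $\{0,\infty\}\cup[1,n^{O(1)}]$. A $(1+\eps)$-approximate $(\min,+)$-product of an $n^a\times n^b$ and an $n^b\times n^c$ matrix can be computed deterministically in time $n^{\omega(a,b,c)+o(1)}$. Likewise, $(1+\eps)$-approximate APSP on $n^a$ nodes takes time $n^{a\omega+o(1)}$.
\end{lemma}

\paragraph{From batches to single updates}
Each of our algorithms defines \emph{states}, which are data structures describing one version of the graph. The following scheduling lemma is standard and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:batch}
Let $\Delta_0\ge\dots\ge\Delta_L$ be powers of two, and let $T\ge n$. Suppose a level-$0$ state can be computed from a graph in time $\Delta_0T$. Suppose that, for $i\ge1$, a level-$(i-1)$ state and at most $2\Delta_{i-1}$ updates yield a level-$i$ state of the updated graph in time $\Delta_iT$, leaving the input intact.

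Then, with $O((L+1)T)$ worst-case time per update, we can always hold a level-$L$ state that is fewer than $2\Delta_L$ updates behind. Preprocessing consists of computing one state per level.
\end{lemma}

\section{Results for Directed Graphs}

Let $\lambda=\lceil\log_2n\rceil+2$. This section proves the following additive version of Theorem~\ref{thm:dir}. Here $\tO$ hides factors polylogarithmic in $nK$.

\begin{theorem}\label{thm:scale}
Let $K\ge\lambda^2$ be an integer and let $G$ be a digraph with positive weights under node updates. We can deterministically maintain a matrix of estimates $\delta(u,v)\ge\dist(u,v)$ such that
\[
\delta(u,v)\le\dist(u,v)+2\lambda^2+2\qquad\text{whenever }\dist(u,v)\le K.
\]
Preprocessing takes time $\tO(n^3K^2)$ and an update takes worst-case time $\tO(n^2K^2)$. For each finite estimate, a walk of at most that length can be reported in constant time per edge.
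\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
Let $K=\lceil(4\lambda^2+4)/\eps\rceil$. For every power of two $D$ with $1\le D\le2nW$, run Theorem~\ref{thm:scale} with the weights multiplied by $K/D$. Scale the estimates back and take their minimum. If $D/2<\dist(u,v)\le D$, then copy $D$ has error at most $(2\lambda^2+2)D/K\le\eps\dist(u,v)$. Diagonal entries are set to $0$.
\end{proof}

\subsection{Paths as Hubs}

A \emph{hub} is a simple path $\pi=(\pi_1,\dots,\pi_p)$ of $G$ with $p\ge1$ and $w(\pi)\le K$. Let $o_j$ be the length of its prefix ending at $\pi_j$.

The \emph{out-table} of $\pi$ has a \emph{slot} $(v,t)$ for every node $v$ and every $t\in\{0,\dots,3K\}$. A slot may be empty, and then its \emph{index} is $0$. Otherwise it holds a walk $P$ of $G$ from some $\pi_j$ to $v$ with $o_j+w(P)\le t$, and its index is $j$. For a node set $F$ put
\[
d_j(v)=\min_{i\ge j}\bigl(o_i+\dist_{G-F}(\pi_i,v)\bigr).
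\]
This is nondecreasing in $j$. For an integer $e\ge0$, slot $(v,t)$ is \emph{$(F,e)$-accurate} if its index is at least $j$ for every $j$ with $d_j(v)+e\le t$. Enlarging $F$ or $e$ preserves accuracy. Note that the hub and the stored walks are allowed to visit $F$.

The \emph{in-table} of $\pi$ is the out-table of the reversed hub in the reversed graph. Thus a nonempty in-slot $(u,t')$ holds a walk $P'$ from $u$ to some $\pi_i$ with $w(P')+w(\pi)-o_i\le t'$. The walks of a table share prefixes: we store them as root paths in a forest whose elements are labelled by nodes.

Let $\delta_\pi(u,v)$ be the minimum of $t'+t-w(\pi)$ over all nonempty in-slots $(u,t')$ and out-slots $(v,t)$ whose walks end at $\pi_i$ and start at $\pi_j$ with $i\le j$. It is $\infty$ if there are none. By sorting, it can be computed in time $\tO(K)$.

\begin{lemma}\label{lem:est}
If $\delta_\pi(u,v)$ is finite, its two slots give a $uv$-walk of length at most $\delta_\pi(u,v)$. If all slots of $\pi$ are $(F,e)$-accurate with $e\le K$, and a $uv$-path $Q$ of $G-F$ with $w(Q)\le K$ meets $\pi$, then $\delta_\pi(u,v)\le w(Q)+2e+2$.
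\end{lemma}

\begin{proof}
Following $P'$, then $\pi$ from $\pi_i$ to $\pi_j$, then $P$, has length $w(P')+o_j-o_i+w(P)\le t'+t-w(\pi)$.

For the second claim, split $Q$ at a node $\pi_j$ into $Q_1$ and $Q_2$. Put
\[
t'=\lceil w(Q_1)+w(\pi)-o_j\rceil+e,\qquad t=\lceil o_j+w(Q_2)\rceil+e.
\]
Both are at most $3K$. By accuracy, the walk of $(u,t')$ ends at or before $\pi_j$, and the walk of $(v,t)$ starts at or after $\pi_j$. Finally, $t'+t-w(\pi)\le w(Q)+2e+2$.
\end{proof}

The next lemma recomputes part of a table. Its recursion follows \cite{Tho04}; see \cite{GK25} for a related offline shortest paths algorithm.

\begin{lemma}[Refilling slots]\label{lem:refill}
Let $B$ be a set of slots of a table, and let all other slots be $(F,e)$-accurate. In time $\tO(nK(|B|+1))$ we can rewrite the slots of $B$ so that they are $(F,e+\lambda)$-accurate. The node sequence of each new walk consists of
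\begin{itemize}
\item an \emph{inherited part}, which is empty or is the walk of a slot outside $B$, followed by
\item at most $\lambda$ \emph{segments}, each of which is a simple path of $G-F$.
\end{itemize}
The forest of the table grows by $O(\lambda nK)$ elements.
\end{lemma}

\begin{proof}
Consider an out-table. Let $X$ be the set of nodes that have a slot in $B$, and let $\top=3K+1$. We define integers $f_j(v)\in[0,\top]$ for $1\le j\le p$. Each value below $\top$ comes with a \emph{witness}: a walk $P$ to $v$ from some $\pi_i$, $i\ge j$, with $o_i+w(P)\le f_j(v)$.

For $z\notin X$, let $f_j(z)$ be the least $t$ for which slot $(z,t)$ has index at least $j$, or $\top$ if there is none. The witness is the walk of that slot. Accuracy gives
\begin{equation}\label{eq:old}
f_j(z)\le d_j(z)+e+1.
\end{equation}
After computing prefix maxima of the indices in time $O(nK)$, we can look up these values by binary search.

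\paragraph{Recursion}
For $v\in X$ set $f_0(v)=0$ and $f_{p+1}(v)=\top$. Start with the interval $(0,p+1)$, at depth $1$. A call on $(a,b)$ with $b-a\ge2$ puts
\[
j=\lfloor(a+b)/2\rfloor,\qquad Y=\{v\in X: f_a(v)<f_b(v)\}.
\]
Each $v\in X\setminus Y$ gets $f_j(v)=f_b(v)$, with the same witness.

If $Y$ is nonempty, run Dijkstra's algorithm on $G[Y\setminus F]$. The initial key of $v$ is the minimum of $f_j(z)+w(z,v)$ over $z\notin Y$ with $f_j(z)<\top$, and of $o_i$ if $v=\pi_i$ with $i\ge j$. Let $g(v)$ be the result, with $g(v)=\infty$ on $Y\cap F$. For $v\in Y$ set
\[
f_j(v)=\min\bigl\{f_b(v),\ \max\{f_a(v),\lceil g(v)\rceil\}\bigr\}.
\]
If $f_j(v)=f_b(v)$, reuse the witness for $b$. Otherwise $g(v)\le f_j(v)$, and the witness is the walk found by Dijkstra's algorithm. It is one segment, possibly preceded by the witness of a node outside $Y$. Then recurse on $(a,j)$ and $(j,b)$.

The depth is at most $\lceil\log_2(n+1)\rceil\le\lambda-1$. By induction, a witness chosen at depth $r$ has at most $r$ segments after its inherited part. Also, $f_j(v)$ is nondecreasing in $j$. At the end, slot $(v,t)\in B$ receives the witness for the largest $j\ge1$ with $f_j(v)\le t$. It becomes empty if there is no such $j$.

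\paragraph{Accuracy}
It suffices to show that a call of depth $r$ produces $f_j(v)\le d_j(v)+e+r+1$ for all $v\in X$. We have $f_a(v)\le d_j(v)+e+r$, either because $a=0$, or by induction and $d_a\le d_j$. Together with \eqref{eq:old}, this gives
\[
f_j(z)\le d_j(z)+e+r\qquad\text{for all }z\notin Y.
\]
Now let $v\in Y$. We may assume $d_j(v)+e+r<\top$. Take a path of $G-F$ that attains $d_j(v)$. If it lies inside $Y$, then $g(v)\le d_j(v)$. Otherwise let $z$ be its last node outside $Y$. Then $f_j(z)<\top$, and the part of the path after $z$ has length at most $d_j(v)-d_j(z)$. So $g(v)\le d_j(v)+e+r$. Rounding up adds at most $1$.

\paragraph{Time}
Fix $v\in X$. Over the intervals of one depth, the differences $f_b(v)-f_a(v)$ sum to at most $\top$. Hence the sets $Y$ have total size at most $\lambda\top|X|$, where $|X|\le\min\{n,|B|\}$. Each run of Dijkstra's algorithm takes time $\tO(n|Y|)$ and creates at most $|Y|$ forest elements. Writing down all values $f_j(v)$ with $v\in X$ takes time $O(n|X|)$.
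\end{proof}

\subsection{Repairing a Group of Hubs}

Let $M=n(3K+1)$ be the number of slots of a table, and put
\[
\Lambda=\lceil\log_2M\rceil+1\ge\lambda,\qquad \tau=48\Lambda^3M.
\]
We first show that congested nodes can be covered by few hubs.

\begin{lemma}[Covering]\label{lem:cover}
Suppose we are given a list of $N$ simple paths, each of length at most $3K$, such that every node is on at most $2\tau$ of them. In time $\tO(n(N+1))$ we can find at most $12\lambda N/\tau$ hubs that cover every node lying on at least $\tau$ of the paths. No node is on more than $4\lambda$ of these hubs.
\end{lemma}

\begin{proof}
Assume $N>0$, and let $C$ be the set of nodes to be covered. Select each path independently with probability $q=\lambda/\tau$. Let $Z$ count the selected paths and $Z_v$ those containing $v$. Consider
\[
\frac{Z}{4qN}+\sum_{v\in C}\mathbf 1[Z_v=0]+\sum_v2^{Z_v-4\lambda}.
\]
The three terms have expectations at most $1/4$, $ne^{-\lambda}$ and $ne^{2\lambda}2^{-4\lambda}$. Each is at most $1/4$, because $2^\lambda\ge4n$.

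The method of conditional expectations \cite{Rag88} finds a selection for which the sum is below $1$. Each node's term has a product form, so deciding one path takes $O(n)$ operations. The selection covers $C$ and satisfies $Z<4qN$ and $Z_v<4\lambda$.

Split each selected path greedily into node-disjoint maximal pieces of length at most $K$. Every piece but the last, together with the edge after it, is longer than $K$. So there are at most three pieces per path.
\end{proof}

A \emph{group} is a collection of hubs with their tables, together with a set $F$ of \emph{forbidden} nodes. The \emph{load} of a node is its total number of occurrences in the walks of all slots of the group.

\begin{lemma}[Repair]\label{lem:repair}
Consider a group of $r\le n^2$ hubs. Assume that its forests have size $\tO(M)$ each and that no stored walk visits a node more than $\lambda^2$ times. Suppose $T$ slots are empty and marked \emph{broken}, and all other slots are $(F,e)$-accurate. We can enlarge $F$ and rewrite some number $R$ of slots, each once and by Lemma~\ref{lem:refill}, so that:
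\begin{enumerate}
\item every slot is $(F,e+\lambda)$-accurate;
\item $R=O(\Lambda T+\tau)$, and every load grows by $O(\Lambda\tau)$;
\item we obtain at most $12\lambda^2R/\tau$ hubs that cover the nodes added to $F$, with no node on more than $4\lambda$ of them.
\end{enumerate}
The time is $\tO(nK(R+r+1))$.
\end{lemma}

\begin{proof}
We keep two counters for each node, both initially zero.
\begin{itemize}
\item $c(v)$ counts the occurrences of $v$ in segments of new walks.
\item $\ell(v)$ counts the occurrences of $v$ in inherited parts of new walks, minus its occurrences in overwritten walks. It may be negative.
\end{itemize}
The load of $v$ grows by exactly $c(v)+\ell(v)$. Define the \emph{price} $x(v)=\frac1n(1+1/\tau)^{\ell(v)}$ and the potential $\Phi=\sum_vx(v)$, which starts at $1$. The price of a walk is the sum of the prices of its nodes, with multiplicity.

\paragraph{Algorithm}
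Process the $2r$ tables one at a time, as follows.
\begin{enumerate}
\item Let $N_\theta$ be the number of slots of the table whose walk has price greater than $\theta$. Choose the least integer $\theta\ge0$ with $N_{\theta+1}\ge N_\theta/2$. Every failure more than halves the count, so $\theta\le\Lambda$.
\item Let $B$ consist of the broken slots of the table and the $N_\theta$ slots of price greater than $\theta$. Apply Lemma~\ref{lem:refill} with the current $F$.
\item Update the counters and prices. Add every node with $c(v)\ge\tau$ to $F$.
\end{enumerate}
Claim 1 holds because $F$ only grows. One table adds at most $\lambda M\le\tau$ to $c(v)$, and segments avoid $F$. So $c(v)\le2\tau$ throughout. Claim 3 follows by applying Lemma~\ref{lem:cover} to the at most $\lambda R$ segments of the new walks, listed with repetitions and oriented as in $G$.

\paragraph{Potential}
Consider one table, with $T'$ broken slots, and put $N=N_\theta$. Let $y^+(v)$ and $y^-(v)$ count the occurrences of $v$ in its inherited parts and in its overwritten walks. Both are at most $\eta\tau$, where $\eta=\lambda^2M/\tau\le1/(48\Lambda)$.

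Use the prices from before this table is processed. Every inherited part has price at most $\theta$. Every overwritten walk has price above $\theta$, and at least half of them have price above $\theta+1$. Thus
\[
\sum_vx(v)y^+(v)\le\theta(T'+N),\qquad \sum_vx(v)y^-(v)\ge(\theta+\tfrac12)N.
\]
For integers $|y|\le\tau$ we have $(1+1/\tau)^y\le1+y/\tau+(y/\tau)^2$. Taking $y=y^+(v)-y^-(v)$, the new potential $\Phi'$ satisfies
\begin{align*}
\tau(\Phi'-\Phi)&\le(1+\eta)\theta(T'+N)-(1-\eta)(\theta+\tfrac12)N\\
&=(1+\eta)\theta T'-\bigl(\tfrac12-\eta(2\theta+\tfrac12)\bigr)N\ \le\ 2\Lambda T'-N/4.
\end{align*}
Summing over the tables gives
\[
0<\tau\Phi_{\rm end}\le\tau+2\Lambda T-(R-T)/4.
\]
Hence $R\le T+8\Lambda T+4\tau$. Moreover $x(v)\le\Phi_{\rm end}\le1+2\Lambda T/\tau=O(n^2)$, so $\ell(v)=O(\tau\log n)$. This proves claim 2.

\paragraph{Time}
One pass down a forest gives the prices of its walks, and passes up the forest give $y^+$ and $y^-$. These cost $\tO(M)$ per table. Listing the segments costs $O(\lambda n)$ per new walk. The rest is bounded by Lemmas~\ref{lem:refill} and~\ref{lem:cover}.
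\end{proof}

\subsection{Batches of Node Updates (Proof of Theorem~\ref{thm:scale})}

A state consists of a graph, a sequence of groups with forbidden sets $F_1,F_2,\dots$, and one balanced search tree for each pair $(u,v)$. The tree is indexed by the hubs $\pi$. It stores $\delta_\pi(u,v)$, the names of two slots attaining it, and subtree minima. The trees are made persistent by path copying \cite{DSST89}, so a copy of the state needs only their $n^2$ root pointers.

A \emph{round} turns a state into a state for the graph in which the nodes of a set $U$ have been updated. It copies the state, updates the graph, and does the following.
\begin{enumerate}
\item Remove every hub that meets $U$, with its tables. Form a pool $\mathcal P$ of hubs from the maximal subpaths of the removed hubs that avoid $U$, and one single-node hub for each node of $U$.
\item For each existing group, add $U$ to its forbidden set. Empty every slot whose walk meets $U$ and mark it broken. Apply Lemma~\ref{lem:repair}, and add the hubs it returns to $\mathcal P$.
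\item While $\mathcal P$ is nonempty, append a new group with hubs $\mathcal P$, no forbidden nodes, and all slots empty and broken. Apply Lemma~\ref{lem:repair} to it with $e=0$, and replace $\mathcal P$ by the hubs returned.
\item Bring the search trees up to date.
\end{enumerate}
The \emph{initial round} builds a state from scratch. It runs steps 3 and 4 with a pool of all $n$ single-node hubs. The \emph{age} of a state is the number of rounds that led to it, including the initial one.

\begin{lemma}\label{lem:round}
Every state of age $\alpha\le\lambda$ has the following properties.
\begin{itemize}
\item[(i)] Every node is on a hub, and every node of $F_i$ is on a hub of a group after the $i$th.
\item[(ii)] All hubs and stored walks exist in the graph of the state. The slots of group $i$ are $(F_i,\alpha\lambda)$-accurate. Each stored walk consists of at most $\alpha\lambda$ simple paths.
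\item[(iii)] There are at most $2\lambda\alpha$ groups, and every node is on at most $1+8\lambda^4$ hubs in total. In each group, all loads are $O(\alpha\Lambda\tau)$.
\end{itemize}
The round producing the state takes time $\tO((|U|+1)n^2K^2)$, or $\tO(n^3K^2)$ if it is the initial round.
\end{lemma}

\begin{proof}
We argue by induction along the execution.

For (i), every node of a removed hub is on a hub of the pool. Every node that becomes forbidden is either in $U$ or on a hub returned by Lemma~\ref{lem:repair}. All these hubs enter a group that is appended later.

For (ii), the hubs and unbroken walks kept in steps 1 and 2 avoid $U$, so the updates do not affect them. The graph $G-(F_i\cup U)$ is unchanged as well. Hence unbroken slots stay accurate. Each table is refilled once per round. This adds $\lambda$ to the error, at most $\lambda$ simple paths to a walk, and $O(\lambda M)$ elements to the forest.

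For (iii), a new group with $r$ hubs rewrites $R=2Mr$ slots. It therefore returns at most $24\lambda^2Mr/\tau\le r/2$ hubs. Starting from at most $n^2$ hubs, step 3 thus creates at most $2\lambda$ groups. So there are at most $2\lambda^3$ calls of Lemma~\ref{lem:repair} in all rounds together.

Counting the pool, step 1 does not increase the number of hubs through any node, and each call increases it by at most $4\lambda$. This gives the bound $1+8\lambda^4$. In particular there are never more than $n(1+8\lambda^4)\le n^2$ hubs, so all assumptions of Lemma~\ref{lem:repair} continue to hold. Each group has been repaired at most $\alpha$ times, which bounds its loads.

For the time, put $\Delta=|U|+1$. Copying the state costs $\tO(nM)$. By (iii), step 1 removes and creates $\tO(\Delta)$ hubs. In step 2 each group has $\tO(\Delta\tau)$ broken slots. So it rewrites $\tO(\Delta\tau)$ slots and returns $\tO(\Delta)$ hubs. By the halving above, step 3 handles $\tO(\Delta)$ hubs in total.

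Altogether $\tO(\Delta nK)$ slots are rewritten, in time $\tO(\Delta n^2K^2)$. In step 4, a rewritten slot affects $n$ values $\delta_\pi(u,v)$ and a removed hub affects $n^2$. Each value takes time $\tO(K)$, which is within the same bound. The initial round is the same calculation with $\Delta=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Apply Lemma~\ref{lem:batch} with $L=\lambda-2$ and $\Delta_i=2^{L-i}$, where a level-$i$ state is a state of age $i+1$. By Lemma~\ref{lem:round} we may take $T=\tO(n^2K^2)$. After each update, one further round on the available level-$L$ state gives a state of age $\lambda$ for the current graph. From its trees we write down $\delta(u,v)=\min_\pi\delta_\pi(u,v)$ for all pairs, with pointers to the hub and the two walks. Lemma~\ref{lem:est} gives the lower bound and the reporting of walks.

Let $Q$ be a shortest $uv$-path with $w(Q)\le K$. Let $i$ be the last group with a hub that meets $Q$. By property (i), such a group exists and $Q$ avoids $F_i$. Lemma~\ref{lem:est} with $e=\lambda^2$ now gives $\delta(u,v)\le w(Q)+2\lambda^2+2$.
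\end{proof}

\section{Results for Undirected Graphs}\label{sec:undir}

This section proves Theorem~\ref{thm:undir}. Constants may depend on $\eps,\zeta,\mu$, and it suffices to reach approximation $1+O(\eps)$. Put $k=\lceil4/\zeta\rceil$ and $b=\lceil n^{1/k}\log n\rceil$.

We may assume that the weights lie in $[1,n/\eps]$. Indeed, for each power of two $D\le2nW$, consider the graph in which edges heavier than $D$ are dropped and weights below $\eps D/n$ are raised to that value. No distance decreases, and a distance in $(D/2,D]$ grows by a factor of at most $1+2\eps$. Running on all these graphs costs a factor $O(\log(nW))$.

\subsection{Shortcuts that Change Slowly}

\begin{lemma}\label{lem:tree}
For a rooted tree $T$ with at most $n$ nodes, we can compute in time $\tO(|T|)$ a family of subpaths, called \emph{blocks}, and a set $\mathcal C_T(z)$ of $O(\log^2n)$ blocks for each node $z$, with two properties. Every edge is in $O(\log n)$ blocks. The path between $z$ and any ancestor $z'$ is a concatenation of $O(\log^2n)$ single edges and blocks from $\mathcal C_T(z)\cup\mathcal C_T(z')$.
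\end{lemma}

\begin{proof}
Decompose $T$ into heavy paths \cite{ST83}, and number the nodes of each from the top, starting at $0$. The blocks are the subpaths with positions $[a2^r,(a+1)2^r]$ for integers $a,r\ge0$. The root path of $z$ meets $O(\log n)$ heavy paths, each in a prefix $[0,y]$. For each of them and each $r$, put into $\mathcal C_T(z)$ the $O(1)$ blocks with $2^r$ edges that come within $2^r$ positions of $0$ or $y$.

The path from $z'$ to $z$ consists of $O(\log n)$ light edges and intervals $[y',y]$ of heavy paths. Here $y'$ is $0$ or the position of $z'$. The maximal blocks inside $[y',y]$ partition its edges. A maximal block with $2^r$ edges comes within $2^r$ positions of $y'$ or $y$, as otherwise the next larger block would fit. So it belongs to $\mathcal C_T(z)\cup\mathcal C_T(z')$.
\end{proof}

\paragraph{One layer}
A \emph{layer} is built from a snapshot $G^0$ of the graph and a set $S$ of sources. For each node $z$, let $N(z)$ be the $b$ sources closest to $z$ in $G^0$, with ties broken by a fixed order. If $z$ reaches fewer than $b$ sources, $N(z)$ contains all that it reaches.

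If $u\in N(z)$, then $u\in N(y)$ for every $y$ on a shortest $uz$-path, since a source that precedes $u$ at $y$ also precedes it at $z$. So $\{z:u\in N(z)\}$ is spanned by a shortest-path tree $T_u$ rooted at $u$, and every node is in at most $b$ trees. Dijkstra's algorithm, settling each node once for each of its $b$ closest sources, finds all trees in time $\tO(bn^2)$. The greedy hitting set algorithm then gives a set $P\subseteq S$ of size $O(|S|\log n/b)$ that meets every $N(z)$ of size $b$ (compare \cite{RTZ05}).

Let $U$ be the set of endpoints of edges updated since the snapshot. A block of a tree $T_u$ is \emph{active} if it belongs to $\mathcal C_{T_u}(z)$ for some $z\in S\cup U$ in that tree, and none of its edges has been updated. Each active block contributes a \emph{shortcut}: an edge between its ends, with the length of the block as its weight. Shortcuts represent paths of the current graph $G$, so they do not alter distances.

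A new layer has $\tO(b|S|)$ shortcuts. By Lemma~\ref{lem:tree}, an update adds or removes $\tO(b)$ of them. They are found in time $\tO(b)$ by keeping, for each block, one flag for each of the two conditions.

\begin{lemma}\label{lem:layer}
Let $u,v\in S\cup U$ and $d=\dist_G(u,v)<\infty$. Using edges of $G$ and shortcuts, there is a walk from $u$ with $O(\log^2n)$ edges that either ends at $v$ and has length at most $d$, or ends in $P\cup U$ and has length at most $2d$.
\end{lemma}

\begin{proof}
If $u\in U$, take the empty walk. Otherwise $u\in S$. Let $z$ be the first node of $U\cup\{v\}$ on a shortest $uv$-path of $G$. No edge before $z$ has been updated, so $\dist_{G^0}(u,z)\le d$.

If $u\in N(z)$, take the path from $u$ to $z$ in $T_u$. Its length is at most $d$. Otherwise, in $G^0$ there are $b$ sources within distance $d$ of $z$, and hence within $2d$ of $u$. Then $N(u)$ contains some $p\in P$ at distance at most $2d$, and we take the path from $u$ to $p$ in $T_p$.

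In both cases, stop the path at its first node in $U$, if it has one. What remains has no updated edge. Its ends lie in $S\cup U$, and one is an ancestor of the other. So all blocks that Lemma~\ref{lem:tree} uses for it are active.
\end{proof}

\paragraph{Several layers}
We build layers $1,\dots,k$ at successive times, with sets $S_i,P_i,U_i$. Put $A_0=V$ and $A_i=P_i\cup U_i$. The source set $S_i$ is the value of $A_{i-1}$ when layer $i$ is built. From then on, $A_{i-1}=S_i\cup U_i$. Let $G^+$ be the multigraph consisting of $G$ and the shortcuts of all existing layers.

\begin{lemma}\label{lem:hop}
Suppose all $k$ layers exist. For some $\beta=O(\log^3n)$, any two connected nodes $u,v$ are joined in $G^+$ by a walk of length at most $(1+2\eps)\dist_G(u,v)$ that can be cut, at nodes of $A_k$, into parts with at most $\beta$ edges each.
\end{lemma}

\begin{proof}
Let $q=\lceil15k/\eps\rceil$. We first prove a claim by the induction of \cite{TZ06,HP19}. For $0\le i\le k$ and all $u,v$ at finite distance $d$, the graph $G^+$ has a walk from $u$ with $O(\log^2n)$ edges that
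\begin{itemize}
\item[(A)] ends at $v$ and has length at most $(1+12i/q)d$, or
\item[(B)] ends in $A_i$ and has length at most $3d$.
\end{itemize}
For $i=0$ the empty walk satisfies (B). For $i\ge1$, split a shortest $uv$-path greedily into at most $q$ pieces of length at most $d/q$, joined by single edges. Call a piece \emph{good} if (A) holds for its ends with $i-1$ in place of $i$. If all pieces are good, concatenation gives (A).

Otherwise let $u'$ be the start of the first bad piece and $v'$ the end of the last. By induction and symmetry, $u'$ and $v'$ reach nodes $a,a'\in A_{i-1}$ by walks of length at most $3d/q$. So $\dist(a,a')\le\dist(u',v')+6d/q$. Go from $u$ to $u'$ through the good pieces, then to $a$, and then follow the walk that Lemma~\ref{lem:layer} gives for $a,a'$ in layer $i$.

In the first case of that lemma we arrive at $a'$, and continue to $v'$ and $v$. The total length is at most $(1+12(i-1)/q)d+12d/q$, which is (A). In the second case we arrive in $A_i$, after a length of at most
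\[
2\dist(u,u')+3d/q+2\dist(u',v')+12d/q\le3d,
\]
which is (B). Each of the $k$ induction steps multiplies the number of edges by $O(q)$, a constant. This proves the claim.

Now traverse a shortest $uv$-path $Q$. Let $y$ be the current node and $t$ the length of $Q$ covered since the last \emph{reset}, initially $0$. Let $y'$ be the last node of $Q$ at most $t/q$ beyond $y$. Apply the claim with $i=k$ to $y,y'$.
\begin{itemize}
\item If (A) holds, as it always does when $t=0$, follow that walk. Stop if $y'=v$, and otherwise take the next edge of $Q$. This increases $t$ by at least $\max\{1,t/q\}$.
\item Otherwise go from $y$ to $A_k$ and back, at a cost of at most $6t/q$, and reset $t$ to $0$.
\end{itemize}
Since $t\le n^2/\eps$, there are $O(\log n)$ steps between resets. The detours cost at most $6w(Q)/q$ in total. So the length is at most $(1+12k/q+6/q)w(Q)\le(1+2\eps)w(Q)$.
\end{proof}

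\subsection{Batch Queries (Proof of Theorem~\ref{thm:undir})}

We count walks with polynomial matrices, as in \cite{San05,BN19,BFN22}. Let $h=\lceil\beta/\eps\rceil+\beta+1$, and work over $\mathbb Z[X]/\langle X^{h+1}\rangle$. All matrices over this ring are kept once for each \emph{scale}, that is, each power of two $D$ with $1\le D\le n^3$.

At scale $D$, a length $y$ is \emph{encoded} by $X^{\lceil y\beta/(\eps D)\rceil}$, and $\infty$ by $0$. Given one polynomial per scale, we \emph{decode} them by taking the minimum over $D$ of $\eps D/\beta$ times the lowest degree of a nonzero term. The result is $\infty$ if all of them vanish.

Consider a sum of products of encoded lengths. No terms cancel, so its decoded value is at least the smallest total length of a product. Conversely, suppose one product has at most $\beta+1$ factors and total length $y\in[1,n^3/2]$. At the scale $D\in[y,2y)$ its degree is at most $y\beta/(\eps D)+\beta+1\le h$. Hence
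\begin{equation}\label{eq:decode}
\text{the decoded value is at most }y+2\eps D\le(1+4\eps)y.
\end{equation}
A product of total length $0$ decodes to $0$.

Let $Z_{uv}$ be the sum of the encoded weights of the $uv$-edges of $G^+$, and let $C=(\mathbb I-Z)^{-1}=\sum_{j=0}^hZ^j$. Then $C_{uv}$ has one product for each $uv$-walk. Suppose some edges change, all with both ends in a set $Y$, and let $E$ be the resulting change of $Z_{Y,Y}$. Expanding $C'=C+CEC+CECEC+\cdots$ gives the Woodbury identity
\begin{equation}\label{eq:wood}
C'=C+C_{V,Y}\,\Gamma\,C_{Y,V},\qquad\Gamma=\sum_{j=0}^{h}(E\,C_{Y,Y})^jE.
\end{equation}
The series is finite because $X$ divides $E$. All coefficients have $\tO(1)$ bits, so ring operations take time $\tO(1)$.

\begin{proof}[Proof of Theorem~\ref{thm:undir}]
For $0\le i\le k$, let $\Delta_i$ be $n^{1-(1-\mu)i/k}$ rounded up to a power of two. A level-$i$ state consists of a graph, layers $1,\dots,i$, and the matrices $C$ of its $G^+$. To obtain it from a level-$(i-1)$ state, we copy that state, pass the updates to its layers, build layer $i$, and apply \eqref{eq:wood}.

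In the schedule of Lemma~\ref{lem:batch}, layer $i$ is used only within $\sum_{j\ge i}2\Delta_j=O(\Delta_i)$ updates of its snapshot. Since $|P_i|=O(|S_i|/n^{1/k})$, induction gives $|A_i|=O(\Delta_i)$.

\paragraph{Computing states}
The step to level $i$ changes $\tO(b\Delta_{i-1})$ edges of $G^+$. So \eqref{eq:wood} needs $\tO(1)$ products of dimensions at most $n\times|Y|\times n$, with $|Y|=\tO(b\Delta_{i-1})$. Split the middle dimension into blocks of size $n^\mu$. As $\Delta_i\ge n^\mu$, the time is
\[
\Delta_i\cdot n^{\omega(1,1,\mu)-\mu+2/k+o(1)}.
\]
This also covers the $\tO(bn^2)$ time for copying and for building the layer. A level-$0$ state takes time $n^{\omega+o(1)}$, which is within this bound for $i=0$. Thus Lemma~\ref{lem:batch} applies, and accounts for the first term of the update time. Since always $|Y|\le n$, preprocessing takes time $n^{\omega+o(1)}+\tO(bn^2)$.

\paragraph{Update}
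After each update, take the available level-$k$ state. Pass the $O(n^\mu)$ missing updates to its layers, recording the changes in temporary storage. Let $Y$ consist of $A_k$ and the endpoints of all changed edges of $G^+$, so $|Y|=\tO(bn^\mu)$. Compute $\Gamma$. The current matrices $C'$ are now given implicitly by \eqref{eq:wood}.

Decode $C'_{Y,Y}$, and use Lemma~\ref{lem:zwick} to compute approximate all-pairs distances $D^*$ in the resulting weighted graph on $Y$. All of this takes time $n^{\mu\omega+3/k+o(1)}$.

\paragraph{Query}
Decode $C'_{I,Y}$, and let $B$ be its approximate $(\min,+)$-product with $D^*$. Then $B_{uy}\ge\dist(u,y)$. By \eqref{eq:decode}, $B_{uy}$ is at most $1+O(\eps)$ times the length of any $uy$-walk of length $O(n^2)$ that can be cut at nodes of $Y$ into parts with at most $\beta$ edges.

Let $\tilde B$ be the entrywise encoding of $B$. We answer the query by decoding
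\begin{equation}\label{eq:answer}
C'_{I,J}+\tilde B\,C'_{Y,J}=C_{I,J}+\Psi_I\,C_{Y,J},\qquad\text{where }\Psi_I=\tilde B+(C_{I,Y}+\tilde B\,C_{Y,Y})\,\Gamma.
\end{equation}
The equality follows from \eqref{eq:wood}.

In entry $(u,v)$ of the left-hand side, every product has total length at least $\dist(u,v)$. So the answer is not too small. For the upper bound, take the walk of Lemma~\ref{lem:hop}. If it has a single part, it appears in $C'_{I,J}$. Otherwise let $y\in A_k\subseteq Y$ be its last cut node. Then $\tilde B\,C'_{Y,J}$ contains the product of $\tilde B_{uy}$ with the at most $\beta$ encoded edges of the last part. In both cases \eqref{eq:decode} bounds the answer by $(1+O(\eps))\dist(u,v)$.

We evaluate the right-hand side of \eqref{eq:answer}. Up to a factor $n^{3/k+o(1)}=O(n^\zeta)$, computing $\Psi_I$ costs $n^{\omega(\delta_1,\mu,\mu)}$ and the last product costs $n^{\omega(\delta_1,\mu,\delta_2)}$. This proves (b). For (a), compute $\Psi_V$ during the update, at cost $n^{\omega(1,\mu,\mu)}$, and let the query read its rows in $I$.
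\end{proof}

\section{Open Problems}

The main remaining question is whether approximate SSSP in weighted \emph{directed} graphs admits an update time polynomially below $n^{1.75}$. Lemmas~\ref{lem:layer} and~\ref{lem:hop} both rely on the symmetry of distances.

Exact APSP in $\tO(n^2)$ worst-case time also remains open. Our tables are small only because lengths are rounded.

For undirected graphs, it would be interesting to replace the term $n^{\omega(1,\mu,\mu)}$ in Theorem~\ref{thm:undir}(a) by $n^{1+\mu}$, and to report paths within the same bounds.

\appendix
\section{Worst-Case Scheduling}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Let $G_t$ be the graph after $t$ updates, and keep a log of the updates. During preprocessing, compute states of all levels for $G_0$, using empty lists of updates.

Whenever $\Delta_i$ divides $t$, start a job that computes a level-$i$ state of $G_t$. Run it for $O(T)$ steps during each of the next $\Delta_i$ updates. At each time, jobs that are due are completed before new ones start. The latest completed level-$i$ state is then always fewer than $2\Delta_i$ updates behind.

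For $i\ge1$, the job starts from the latest completed level-$(i-1)$ state and the logged updates that this state is missing. There are fewer than $2\Delta_{i-1}$ of them, so the job finishes in time. The level-$0$ jobs keep a private copy of the graph, which each job first advances by $\Delta_0$ logged updates. At most one job per level runs at any time, so an update takes time $O((L+1)T)$.
\end{proof}

\end{document}
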